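# A viscous capillary problem and its dimension reduction to the Hele-Shaw flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a viscous liquid between two plates at a distance of order $\varepsilon$. The liquid obeys the Stokes equations with Navier slip, and its meniscus meets the plates at Young's angles along moving contact lines. We prove that, as $\varepsilon\downarrow0$, this three-dimensional free boundary problem reduces to the Hele-Shaw problem with surface tension. Given any smooth solution of the latter on $[0,T]$, the three-dimensional problem with nearby initial data has a solution on all of $[0,T]$. Up to logarithms, the two differ by $\varepsilon^{1/2}$ plus the initial error. The result holds for all contact angles in $(0,\pi)$, for one or two fluids, and without any smallness condition on the limiting flow. It also gives a two-term expansion of the adhesive force between moving plates.

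**Contents.** 1. Introduction. 2. Mathematical setting and main results. 3. Proofs. Appendix A. Fractional derivatives across the gap. Appendix B. The norms in time.

## 1. Introduction

A drop caught between two sheets of glass moves when the sheets are tilted, squeezed or pulled apart. Flows of this kind occur in adhesive joints, moulds and rock fractures. They are almost always described by a two-dimensional model going back to Hele-Shaw [HS] and to Saffman and Taylor [ST]; see [STW] for moving plates. In this model the flux obeys Darcy's law, and the pressure jumps across the edge of the drop in proportion to its curvature.

The usual derivation assumes a parabolic velocity profile across the gap. That assumption fails at the free boundary, where such a profile would shear the meniscus apart. Moreover, the meniscus typically has curvature of order $1/\varepsilon$, so the curvature retained in the model is only a correction. Park and Homsy [PH] computed this correction by matched asymptotics in the perfectly wetting case, and found that it carries a factor $\pi/4$.

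On the rigorous side, Darcy's law in a thin gap is classical when there is no free boundary [BC]. Thin-layer limits of diffuse-interface models are treated formally in [DGL] and rigorously in [CJW]. A meniscus in a planar strip is treated formally in [LBP]. The lubrication limits of [GP, KM] concern free surfaces of small slope. To our knowledge, the Hele-Shaw free boundary problem has not been derived rigorously from the three-dimensional one.

One obstacle is the limited existence theory for moving contact lines. Slip is needed for finite dissipation [HuS], and even with slip the flow is singular. Schweizer [Sch] treated a right contact angle in the plane. For a dynamic angle, which supplies extra dissipation, Guo and Tice [GT] proved stability of planar equilibria. Guo, Tice and Yang [GTY] obtained a priori estimates near three-dimensional equilibria. For a fixed angle, Gnann, Knüpfer, Lam, Masmoudi and Sauer [GKLMS] proved local well-posedness in the plane, for small angles and small data satisfying two compatibility conditions.

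The static problem was recently reduced by Dondl, Pastewka, Sciaraffia and Wang [DPSW]. They showed that the first correction in the $\Gamma$-expansion of Gauss's energy is a weighted perimeter $F^1$. They then used the reduced energy to simulate drops between moving plates, and derived the force on the plates formally.

We prove the dynamic reduction (Theorem 2.3). The Stokes flow exists on every compact time interval on which the Hele-Shaw flow is smooth, and converges to it with a rate. The line tension of the limit is the weight in $F^1$. Existence is part of the conclusion, and Young's law is the only compatibility condition on the data. Corollary 2.6 justifies the force formula of [DPSW] along these flows and adds its viscous part.

As in other singular limits [ABC], we correct an approximate solution. The main point is a linear theory, uniform in $\varepsilon$, which needs no analysis of corner singularities. A Piola transform, also used in [GKLMS], makes the kinematic condition linear. The linearised problem is then coercive in space-time after Kaplan's Hilbert transform device [Ka]. By an argument of Šneĭberg's type [Sn], coercivity survives a small fractional derivative across the gap. Together with one derivative along the contact line (compare [GTY]), this controls the slope of the meniscus uniformly. A weight in time handles the initial layer; the use of time weights to remove compatibility conditions was suggested in [GKLMS].

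Section 2 describes the two models and states the results, which are proved in Section 3. Two appendices contain the tools on function spaces.

## 2. Mathematical setting and main results

Let $I=(0,1)$. As in [DPSW], the container is
$$\Omega_\varepsilon(t)=\{(x,x_3)\in\mathbf T^2\times\mathbf R:\ \varepsilon h_0(x)<x_3<\varepsilon z(t)+\varepsilon h_1(x)\},$$
where the profiles $h_i$ have mean zero and $z(0)=1$. The gap is $g=z+h_1-h_0>0$, and the rescaled height $y\in I$ is defined by $x_3=\varepsilon(h_0+yg)$. The plates have relative adhesion coefficients $\sigma_0(x),\sigma_1(x)\in(-1,1)$. All data are smooth, and $h_i,\sigma_i$ may depend smoothly on $\varepsilon\in[0,1]$.

Gauss's energy $F_\varepsilon$ of a liquid region is the area of its meniscus plus the integrals of $\sigma_i$ over the wetted parts of the plates. We put
$$\overline\sigma=\sigma_0+\sigma_1,\qquad \sigma(x,y)=(y-1)\sigma_0+y\sigma_1,\qquad \tau=g\int_0^1\sqrt{1-\sigma^2}\,dy,$$
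so that $F^1(E)=\int_{\partial E}\tau$.

The leading Laplace pressure is $\overline\sigma/(\varepsilon g)$. Line tension competes with it when its spatial variation is of order one. We therefore assume that
$$\overline\sigma/g=\lambda^*(t)+\varepsilon\,\Pi(t,x,\varepsilon)\tag{2.1}$$
with $\lambda^*$ and $\Pi$ smooth. This holds for flat homogeneous plates. More generally it holds for constant $\sigma_i$ and $g=z(t)+\varepsilon\zeta(x)$, with $\lambda^*=\overline\sigma/z$ and $\Pi=-\overline\sigma\zeta/(zg)$. It also holds for arbitrary profiles when $\overline\sigma\equiv0$.

The liquid ($+$) occupies $E_\varepsilon(t)\subset\Omega_\varepsilon(t)$. We treat two cases together:

- *One fluid.* The vapour is passive, and the fluid region is $O_\varepsilon=E_\varepsilon$.
- *Two fluids.* A second fluid ($-$) fills the complement, $O_\varepsilon=\Omega_\varepsilon$, and $z\equiv1$.

Each fluid has a constant viscosity $\mu_\pm>0$, a constant friction coefficient $\beta_\pm>0$, and a smooth horizontal body force $b_\pm(t,x)$. We drop the index when it is determined by the position. The plate velocity $w$ is $0$ below and $\varepsilon\dot z\,\mathbf e_3$ above.

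With a suitable unit of time, the equations are
$$-\varepsilon^2\operatorname{div}(2\mu\nabla^{\rm s}u)+\nabla p=b,\qquad\operatorname{div}u=0,$$
where $\nabla^{\rm s}$ is the symmetric gradient. On the plates the fluid slips, with slip length $\varepsilon\mu/\beta$. The meniscus moves with the fluid, and the stress jump across it is its mean curvature vector. Its outer normal $\mathbf n$ satisfies *Young's law* $\mathbf n\cdot\mathbf n_{\partial\Omega_\varepsilon}=\sigma_i$ on the contact lines. We use the variational form of this system.

**Definition 2.1.** A *solution* consists of regions $E_\varepsilon(t)$, whose menisci are $C^1$ up to the plates and obey Young's law, and of divergence-free fields $u(t)$, bounded in $H^1(O_\varepsilon(t))$, with $u-w$ tangent to the plates. We require
$$\frac d{dt}\int_{E_\varepsilon}\psi=\int_{E_\varepsilon}\partial_t\psi+u\cdot\nabla\psi$$
for all smooth $\psi$. For almost every $t$ we also require
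$$\varepsilon\int_{O_\varepsilon}2\mu\nabla^{\rm s}u:\nabla^{\rm s}\mathbf X+\int_{\partial O_\varepsilon\cap\partial\Omega_\varepsilon}\beta(u-w)\cdot\mathbf X+\frac1\varepsilon\,\delta F_\varepsilon(E_\varepsilon)[\mathbf X]-\frac1\varepsilon\int_{O_\varepsilon}b\cdot\mathbf X=0\tag{2.2}$$
for all smooth $\mathbf X$ which are tangent to the plates and divergence-free in $O_\varepsilon$. Here $\delta F_\varepsilon$ denotes the first variation.

In the reduced problem all coefficients are evaluated at $\varepsilon=0$. Let $E(t)\subset\mathbf T^2$ have boundary $\Gamma(t)\neq\varnothing$, with outer normal $\nu$, curvature $H=\operatorname{div}_\Gamma\nu$ and normal velocity $V_\Gamma$. In each fluid set
$$v=-\Bigl(\frac{g^2y(1-y)}{2\mu}+\frac g{2\beta}\Bigr)(\nabla p-b),\qquad q=g\int_0^1v\,dy=-\Bigl(\frac{g^3}{12\mu}+\frac{g^2}{2\beta}\Bigr)(\nabla p-b).$$
The *Hele-Shaw problem* is
$$\begin{aligned}\dot z+\operatorname{div}q&=0&&\text{in each fluid},\\ gV_\Gamma&=q\cdot\nu&&\text{on }\Gamma(t),\text{ for each fluid},\\ p_+-p_-&=g^{-1}(\tau H+\nabla\tau\cdot\nu)+\Pi&&\text{on }\Gamma(t),\end{aligned}\tag{2.3}$$
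with $p_-=0$ for one fluid. When $b=0$ and $z$ is constant, this is a gradient flow of $F^1(E)+\int_Eg\Pi$. See [ES] for the classical existence theory.

We fix a smooth solution of (2.3) on $[0,T]$, and extend $p_\pm$, and hence $v_\pm$, smoothly across $\Gamma(t)$. Nearby menisci are described in a moving frame.

**Lemma 2.2.** There are a smooth set $E_*$ and diffeomorphisms $\Psi=\Psi_{t,\varepsilon}$ of $\mathbf T^2$, smooth in $(t,\varepsilon)$, such that $\Psi_{t,0}(E_*)=E(t)$ and $(g\circ\Psi)\det\nabla\Psi=1$ near $\overline O$. Here $O=E_*$ for one fluid and $O=\mathbf T^2$ for two.

The map
$$\Phi(x,y)=\bigl(\Psi(x),\ \varepsilon(h_0+yg)(\Psi(x))\bigr)$$
sends $\mathbf T^2\times I$ onto $\Omega_\varepsilon(t)$. Its Jacobian is $\varepsilon$ near $Q=O\times I$. In a thin collar of $\Gamma_*=\partial E_*$ we choose coordinates $(r,s)\in(-r_0,r_0)\times\Gamma_*$ in which $dx=dr\,ds$ and $E_*=\{r<0\}$.

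A small function $f$ on $\Sigma=\Gamma_*\times I$ then describes the meniscus $\Phi(\{r=f(s,y)\})$. We write
$$Jf=(f,\ \partial_sf,\ \varepsilon^{-1}\partial_yf),$$
and number these components $0,1,2$. The expected meniscus is $f^{\rm a}=\varepsilon\varphi$, where
$$\partial_y\varphi=-\frac{g^2|\partial_s\Psi|\,\sigma}{\sqrt{1-\sigma^2}}\bigg|_{r=0,\ \varepsilon=0},\qquad\int_0^1\varphi\,dy=0 .$$
Here and below, functions of $x$ are composed with $\Psi$ when needed. To leading order, $f^{\rm a}$ is swept out by circular arcs along $\Gamma(t)$. It is the optimal profile of [DPSW].

**Theorem 2.3.** There are $\varepsilon_0,C>0$ with the following property. Let $\varepsilon<\varepsilon_0$, and let the meniscus $f^{\rm in}$ obey Young's law and
$$d:=\|J(f^{\rm in}-f^{\rm a}(0))\|_{H^2(\Sigma)}\le|\log\varepsilon|^{-4}.$$
Then there is a solution on $[0,T]$ whose meniscus is a graph $f(t)$ with $f(0)=f^{\rm in}$. It satisfies
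$$\sup_{t\le T}\|J(f-f^{\rm a})\|_{L^\infty(\Sigma)}+\Bigl(\int_0^T\frac1\varepsilon\int_{O_\varepsilon}|u-(v,0)|^2\Bigr)^{1/2}\le CR_\varepsilon,$$
where $R_\varepsilon=|\log\varepsilon|^2(\varepsilon^{1/2}+d)$, and $v=v_\pm$ according to the fluid present at the point.

Admissible data with $d=O(\varepsilon)$ always exist, as we show after Lemma 3.1. Formula (3.1) below gives the following consequence at once.

**Corollary 2.4 (Dimension reduction).** Uniformly on $[0,T]$, the horizontal projection of the meniscus lies within Hausdorff distance $CR_\varepsilon$ of $\Gamma(t)$. If $|E_\varepsilon|=\varepsilon a$, then
$$\varepsilon^{-1}\bigl(F_\varepsilon(E_\varepsilon(t))-\lambda^*a\bigr)=F^1(E(t))+\int_{E(t)}g\Pi+O(R_\varepsilon).$$

**Remark 2.5.** For flat homogeneous plates the pressure jump is $\kappa H$, where $\kappa=\int_0^1\sqrt{1-\sigma^2}\,dy$. If $\sigma_0=\sigma_1\to\pm1$, then $\kappa$ tends to the value $\pi/4$ of [PH]. The constants in Theorem 2.3 are not claimed to be uniform in this limit, nor as $\beta\to\infty$. Uniqueness is obtained within the ball used in the fixed point argument.

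We turn to the vertical force $\mathfrak f_\varepsilon$ which must be applied to the upper plate, counted positive when the liquid is adhesive. It is defined by virtual work. Let $w'$ be $0$ on the lower plate and $\varepsilon\mathbf e_3$ on the upper one. Let $\mathbf X$ be smooth and divergence-free in the liquid, with $\mathbf X-w'$ tangent to the plates. Then $\mathfrak f_\varepsilon$ is the left side of (2.2), with $\mathbf X-w'$ in the friction term and with the plates displaced by $w'$ in $\delta F_\varepsilon$. By (2.2), it does not depend on the choice of $\mathbf X$.

**Corollary 2.6.** For one fluid, constant $\sigma_i$ and $g=z(t)+\varepsilon\zeta(x)$, the solution of Theorem 2.3 satisfies
$$\mathfrak f_\varepsilon=-\frac{\overline\sigma a}{\varepsilon z^2}+\kappa|\Gamma(t)|+\frac{\overline\sigma}{z^2}\int_{E(t)}\zeta-\int_{E(t)}p+O(R_\varepsilon)\qquad\text{in }L^2(0,T).$$

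**Remark 2.7.** For a drop at rest with constant pressure $p$, this is the expansion of the formal force of [DPSW], up to its sign convention and scaling. For a disc of radius $\varrho$ between flat plates with $b=0$, the last integral contributes the viscous force $\frac\pi8\dot z\varrho^4\bigl(\frac{z^3}{12\mu}+\frac{z^2}{2\beta}\bigr)^{-1}$. This is Stefan's adhesion law with slip.

## 3. Proofs

We first rewrite the problem on $Q$ (Lemmas 3.1 and 3.2). We then invert its linearisation (Lemma 3.3 and Propositions 3.4 and 3.5), and conclude by a contraction. Throughout, $\varepsilon$ is small and the constants in $\lesssim$ are independent of it. We fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ near $0$, and write $L=|\log\varepsilon|$.

*Proof of Lemma 2.2.* Let first $\varepsilon=0$. We extend $q_+$ from $E(t)$ to a smooth field $\tilde q$ with $\dot z+\operatorname{div}\tilde q=0$ near the closed fluid region.

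For one fluid, take any smooth extension and correct its normal component outside $E(t)$ by integrating along the normals. For two fluids, $q$ is divergence-free on $\mathbf T^2$, so $q=c(t)+\nabla^\perp\psi$, and we extend $\psi|_{E(t)}$ smoothly.

The flow of $\tilde q/g$ transports $E(t)$, and it transports the measure $g\,dx$ near the fluid. Now $g(0,\cdot,0)$ has mass $1$, and $g(t,\cdot,\varepsilon)$ has mass $z(t)$ for every $\varepsilon$. It therefore suffices to compose this flow on either side with Moser's diffeomorphisms between smooth positive densities of equal mass [Mo]. These depend smoothly on parameters and reduce to the identity when the densities agree. ∎

### 3.1. The capillary terms

**Lemma 3.1.** There are functions $\Pi^\varepsilon=\Pi\circ\Psi+O(\varepsilon)$ and $e(t,s,y,\varepsilon;j)$, $j=(j_0,j_1,j_2)$, smooth up to $\varepsilon=0$, such that a region of volume $\varepsilon a$ with meniscus $f$ has
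$$\varepsilon^{-1}(F_\varepsilon-\lambda^*a)=\int_{E_*}\Pi^\varepsilon+\int_\Sigma e(Jf).\tag{3.1}$$
Write $e'=(\partial_0e,\partial_1e,\partial_2e)$ and $e''$ for the derivatives in $j$, and put $J^{\rm a}=Jf^{\rm a}$. Then:

1. Young's law is equivalent to $\partial_2e(Jf)=0$ at $y=0,1$.
2. The $(j_1,j_2)$ block of $e''(J^{\rm a})$ is uniformly positive definite.
3. There is $P^{\rm a}(t,s,y)\in\mathbf R^3$, of size $O(\varepsilon)$ with all its derivatives, such that $P^{\rm a}_2=\partial_2e(J^{\rm a})$ at $y=0,1$ and
$$\int_\Sigma e'(J^{\rm a})\cdot J\xi=\int_\Sigma(p_+-p_-)\xi+\int_\Sigma P^{\rm a}\cdot J\xi,\qquad\xi\in H^1(\Sigma).$$

*Proof.* We move the wall energy into the interior, as in [DPSW]. Let $A_i=(1+\varepsilon^2|\nabla h_i|^2)^{1/2}$ and
$$S=g^{-1}\bigl((y-1)\sigma_0A_0+y\sigma_1A_1\bigr).$$
By (2.1), $\partial_yS=\lambda^*+\varepsilon\Pi^\varepsilon$, which defines $\Pi^\varepsilon$. The wall energy is the integral of $S$ over the section $y=1$ of the pulled-back liquid region, minus that over the section $y=0$. Writing this difference as the integral of a $y$-derivative gives (3.1), with
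$$e=|T_1\times T_2|+Sj_2+\int_0^{j_0}\Pi^\varepsilon dr,\qquad T_1=\partial_s\Phi+j_1\partial_r\Phi,\quad T_2=g\mathbf e_3+j_2\partial_r\Phi,$$
evaluated at $r=j_0$.

We have $\partial_2e=\mathbf n\cdot(\partial_s\Phi\times\partial_r\Phi)+S$, if $(r,s)$ is positively oriented. At $y=i$ this equals $\pm g^{-1}A_i(\sigma_i-\mathbf n\cdot\mathbf n_{\partial\Omega_\varepsilon})$, which proves (1).

At $\varepsilon=0$,
$$e=\sqrt{g^2|\partial_s\Psi+j_1\partial_r\Psi|^2+g^{-2}j_2^2}+g^{-1}\sigma j_2+\int_0^{j_0}\Pi\,dr .$$
The square root is the Euclidean norm restricted to an affine plane which misses the origin, so (2) follows.

The minimum of the first two terms over $j_2$ is $g\sqrt{1-\sigma^2}\,|\partial_s\Psi+j_1\partial_r\Psi|$. For $j_0=j_1=0$ it is attained at $j_2=\partial_y\varphi$, and hence $\partial_2e(J^{\rm a})=O(\varepsilon)$. Moreover, $\int_0^1\min_{j_2}e\,dy$ is the Lagrangian of $F^1(E)+\int_Eg\Pi$ for curves $r=f(s)$. By the envelope theorem and (2.3), the function
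$$N=\bigl(\partial_0e(J^{\rm a})-\partial_s[\partial_1e(J^{\rm a})]\bigr)\big|_{\varepsilon=0}-(p_+-p_-)$$
has mean zero in $y$. Integration by parts now gives (3), with $P^{\rm a}_0=O(\varepsilon)$, $P_1^{\rm a}=0$ and $P_2^{\rm a}=\partial_2e(J^{\rm a})-\varepsilon\int_0^yN$. ∎

To obtain admissible initial data, take
$$f^{\rm in}=f^{\rm a}(0)+\varepsilon^2\bigl(c_0(s)\,y(1-y)^2+c_1(s)\,y^2(y-1)\bigr).$$
At $y=i$ the correction changes only $(Jf)_2$, and changes it by $\varepsilon c_i$. Since $\partial_2e(J^{\rm a})=O(\varepsilon)$ and $\partial_2^2e>0$, the implicit function theorem gives uniformly smooth $c_i$ for which Young's law holds. Then $d=O(\varepsilon)$.

### 3.2. Function spaces

For a field $U=(U^x,U^y)$ on $Q$ put
$$\hat U=(U^x,\varepsilon U^y),\qquad\nabla_\varepsilon=(\varepsilon\nabla_x,\partial_y),\qquad\mathcal JU=(\hat U,\nabla_\varepsilon\hat U),\qquad\gamma U=U^r|_{r=0}.$$
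Let $V_0$ be the space of divergence-free $H^1$ fields with $U^y=0$ at $y=0,1$, normed by $\|\mathcal JU\|_{L^2}$.

We expand $U^x$ and scalar functions in $\cos\pi ny$, and $U^y$ in $\sin\pi ny$. Let $\Lambda$ multiply the $n$th mode by $1+n$. It preserves the constraints in $V_0$ and commutes with $\gamma$. For $|\alpha|\le\frac14$, let $V_\alpha$ be the space with norm $\|\Lambda^\alpha U\|_{V_0}$. This norm is equivalent to $\|\mathcal JU\|_{L^2(O;H^\alpha(I))}$.

Let $\chi_0(r)$ be a cut-off in the collar which equals $1$ for $|r|\le r_0/2$. The flow of $\chi_0\partial_s$ preserves area and both fluids. Its push-forward acts on each $V_\alpha$, commutes with $\Lambda$, and translates $\gamma U$ in $s$. We call its generator $\mathcal L$.

For $\delta\in(0,\frac14]$, to be fixed in Section 3.4, we use the graph norms on
$$\mathbf V=\{U:\ U,\mathcal LU\in V_\delta\},\qquad\mathbf V'=\{F:\ F,\mathcal LF\in(V_{-\delta})^*\}.$$
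The $\mathbf V'$ norm of $X\mapsto\int_QR\cdot\mathcal JX$ is controlled by the $L^2(O;H^\delta)$ norms of $R$ and $\chi_0\partial_sR$. That of $X\mapsto\int_OR\cdot\hat X|_{y=i}$ is controlled by their $L^2$ norms, because $\hat X\in L^2(O;H^{1-\delta})$.

On $\Sigma$ we denote the Fourier modes in $s$ by $k$, and use
$$\mathbf H=H^1(\Gamma_*;H^\delta(I)),\qquad\mathbf N=H^1(\Gamma_*;H^{1/2+\delta}(I)),$$
$$\|\phi\|_{\mathbf Z}^2=\|\phi\|_{\mathbf N}^2+\sum_k(1+k^2)\,\varepsilon|k|\,\|\phi_k\|^2_{H^\delta}.$$
Then $H^2(\Sigma)\subset\mathbf Z\subset\mathbf N\subset C(\overline\Sigma)$, uniformly in $\varepsilon$. By Appendix A, $\mathbf N$ is an algebra on which smooth functions act smoothly, and $\mathbf N\cdot\mathbf H\subset\mathbf H$.

We put $m=1+|k|+\pi|n|/\varepsilon$. The one-dimensional trace inequality in $r$, applied to each mode in the collar, gives
$$\sum_{k,n}(1+n)^{2\alpha}(1+\varepsilon m)\sup_r|\hat X_{kn}(r)|^2\lesssim\varepsilon^{-1}\|X\|_{V_\alpha}^2.\tag{3.2}$$

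Finally, for $P:\Sigma\to\mathbf R^3$ we write $P^\sharp$ for the functional $X\mapsto\int_\Sigma P\cdot J\gamma X$ on
$$\mathcal V=\{X\in V_0:\gamma X\in H^1(\Sigma)\}.$$

### 3.3. The viscous terms

Let $f=f^{\rm a}+\eta$. We extend $\eta$ to a 2-periodic function of $y$, by a linear operator which fixes constants and is bounded on $H^\alpha$ for $0\le\alpha\le2$. Using the Fourier coefficients $\eta_{kn}$ of this extension, set
$$\theta=\varepsilon\varphi\,\chi\Bigl(\frac r{K\varepsilon}\Bigr)+\sum_{k,n}\eta_{kn}\,\chi\Bigl(\frac{2mr}{r_0}\Bigr)\mathrm e^{iks+i\pi ny},\qquad\Theta(r,s,y)=(r+\theta,s,y).$$
The constant $K\geq1$ is chosen so that the first term has $r$-derivative at most $\frac14$ in modulus.

Let $G=(\theta,\partial_r\theta,\partial_s\theta,\varepsilon^{-1}\partial_y\theta)$. The mode $(k,n)$ contributes $O(m|\eta_{kn}|)$ to $G$ and $O(\varepsilon m^2|\eta_{kn}|)$ to $\nabla_\varepsilon G$, on an $r$-interval of length $O(1/m)$. Also
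$$\sum_{k,n}(1+k^2)(1+|n|)^{2\delta}(1+\varepsilon m)\,m^2|\eta_{kn}|^2\lesssim\|J\eta\|_{\mathbf Z}^2.$$
Hence the part of $G$ which is linear in $\eta$ is $O(\|J\eta\|_{\mathbf Z})$ in the norm
$$\|G\|_{L^\infty_r\mathbf N}+\varepsilon^{-1/2}\|\nabla_\varepsilon G\|_{L^2_r\mathbf H}.\tag{3.3}$$
The remaining part and its time derivatives are bounded in this norm, because they are supported in $|r|\le K\varepsilon$.

Consequently there is $c_*>0$, independent of $\varepsilon$, such that $\Theta$ is a $C^1$ diffeomorphism whenever $\|J\eta\|_{\mathbf Z}\le c_*$. The map $\Xi=\Phi\circ\Theta$ then sends $Q$ onto the fluid region. We write the velocity as
$$u=\mathcal PU+u^\Phi,\qquad(\mathcal PU)\circ\Xi=\frac{\nabla\Xi\,U}{1+\partial_r\theta},\qquad u^\Phi=\partial_t\Phi\circ\Phi^{-1}.$$
The Piola transform $\mathcal P$ preserves vanishing divergence and tangency to the plates. The frame velocity $u^\Phi$ is divergence-free in the fluid, and $u^\Phi-w$ is tangent to the plates.

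The graph $r=f$ is carried by the field $\nabla\Theta\,U/(1+\partial_r\theta)$. Its scalar product with $(1,-\partial_sf,-\partial_yf)$ is $\gamma U$. The transport equation is therefore exactly
$$\partial_tf=\gamma U.\tag{3.4}$$

We next define the approximate velocity. At $\varepsilon=0$, write
$$(\nabla\Psi)^{-1}(v\circ\Psi-\partial_t\Psi)=\overline U(t,x)+\partial_yZ,\qquad Z=0\text{ at }y=0,1.$$
By (2.3) and Lemma 2.2, the average $\overline U$ is divergence-free in each fluid and tangent to $\Gamma_*$. In the collar it thus equals $\nabla^\perp\psi$, where $\psi$ is piecewise smooth and vanishes at $r=0$.

Let $U^{\rm a}$ be the field obtained from $(\overline U+\partial_yZ,\,-\operatorname{div}_xZ)$ by the replacements
$$\psi\to(1-\chi(r/\varepsilon))\,\psi,\qquad Z\to(1-\chi(r/\varepsilon))\,Z+\varepsilon\chi(r/\varepsilon)\Bigl(\int_0^y\partial_t\varphi\Bigr)\partial_r .$$
Then $U^{\rm a}\in V_0$ and $\gamma U^{\rm a}=\partial_tf^{\rm a}$. The field $\hat U^{\rm a}$ is bounded, and so are its repeated derivatives by $\partial_t$, $\nabla_\varepsilon$ and $\chi_0\partial_s$.

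Insert $u=\mathcal P(U^{\rm a}+U)+u^\Phi$ and $\mathbf X=\mathcal PX$ in (2.2), and replace the capillary term by $\int_\Sigma(p_+-p_-)\gamma X$. The resulting expression is affine in $U$. We denote it by
$$\langle\mathcal A(t,\eta)U+\mathcal R(t,\eta),X\rangle,$$
and put $A(t)=\mathcal A(t,0)$.

**Lemma 3.2.** The following hold uniformly in $\varepsilon$.

1. The form $A(t)$ is coercive on $V_0$, and bounded on $V_\alpha\times V_{-\alpha}$ for $|\alpha|\le\frac14$. Its derivative along the flow of $\chi_0\partial_s$ obeys the same bounds.
2. The maps $\mathcal A$ and $\mathcal R$, with values in $L(\mathbf V,\mathbf V')$ and $\mathbf V'$, have bounded derivatives of every order on $[0,T]\times\{\|J\eta\|_{\mathbf Z}<c_*\}$.
3. $\|\mathcal R(t,0)\|_{\mathbf V'}+\|\partial_t\mathcal R(t,0)\|_{\mathbf V'}\lesssim\varepsilon^{1/2}$.

*Proof.* We have $(\mathcal PU)\circ\Xi=M(G)\hat U$, and $\varepsilon\nabla$ pulls back to $\tilde M(G)\nabla_\varepsilon$. The matrices $M$ and $\tilde M$ are invertible, and smooth in $(t,x,y,\varepsilon,G)$ up to $\varepsilon=0$. The bulk part of $\langle\mathcal AU,X\rangle$ is therefore a sum of terms
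$$\int_Q\mu\,c(G)\,\ell(U)\,\ell'(X).$$
Here $c$ is smooth, and $\ell(U)$ is a component either of $\mathcal JU$ or of $\nabla_\varepsilon G\otimes\hat U$. The same holds for $\ell'(X)$. The wall terms have the form $\int_O\beta\,c(G)\hat U\cdot\hat X$ at $y=0,1$.

(1) For $\eta=0$ the coefficients are bounded, together with their derivatives by $\partial_y$ and $\chi_0\partial_s$. This gives the upper bounds.

For coercivity, cover $O$ with bounded overlap by squares of side $\varepsilon$, taken in the coordinates $(r,s)$ near $\Gamma_*$. Map the columns over these squares by $\Xi$, and dilate by $1/\varepsilon$. Up to translations, we obtain images of the unit cube under maps which, with their inverses, are bounded in $C^2$. This family is precompact in $C^1$, so Korn's inequality
$$\|u\|_{H^1}\lesssim\|\nabla^{\rm s}u\|_{L^2}+\|u\|_{L^2(\text{bottom})}$$
holds on these cells with a uniform constant. Scaling back and summing gives $\|U\|_{V_0}^2\lesssim\langle AU,U\rangle$.

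(2) Only the region $|r|<r_0/2$ needs attention, since $G=0$ elsewhere. By (3.2),
$$\|\hat U\|_{L_r^\infty\mathbf N}\lesssim\varepsilon^{-1/2}\|U\|_{\mathbf V}.$$
Together with (3.3), this shows that $R=\mu\,c(G)\ell(U)$ is bounded in $L_r^2\mathbf H$ by $C\|U\|_{\mathbf V}$. That suffices when $\ell'(X)$ is a component of $\mathcal JX$.

Otherwise we use $H^\delta(I)\subset L^{2/(1-2\delta)}$, $H^{1/2-\delta}(I)\subset L^{1/\delta}$ and (3.2). They give
$$\|R\,\nabla_\varepsilon G\|_{L^1_rH^1_sL_y^{1/(1-2\delta)}}\lesssim\varepsilon^{1/2}\|U\|_{\mathbf V},\qquad\|\hat X\|_{L^\infty_rL^2_sL_y^{1/\delta}}\lesssim\varepsilon^{-1/2}\|X\|_{V_{-\delta}}.$$
Hölder's inequality bounds the functional and its $s$-derivative. On the walls, $c(G)\in L^\infty_rH^1_s$ and $\hat U\in L^2_rH^1_s$, which is enough.

These estimates are multilinear in $c(G)$, $\nabla_\varepsilon G$ and $U$, and the map $G\mapsto c(G)$ is smooth on $L_r^\infty\mathbf N$. They therefore also bound all derivatives of $\mathcal A$. The terms of $\mathcal R$ which depend on $\eta$ have the same form, with $\hat U$ replaced by $\hat U^{\rm a}$ or by a constant. The remaining term is
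$$\int_\Sigma(p_+-p_-)\gamma X=\int_Q\nabla_x(p\circ\Psi_{t,0})\cdot X^x,\tag{3.5}$$
where the gradient is taken in each fluid. It is bounded in $\mathbf V'$ with its time derivatives.

(3) Call a coefficient *negligible* if it is $O(\varepsilon+\mathbf 1_{|r|\le K\varepsilon})$, together with its repeated derivatives by $\partial_t$, $\partial_y$ and $\chi_0\partial_s$. Bulk and wall functionals with negligible coefficients satisfy the claimed bound.

Outside the layer $|r|\le K\varepsilon$ we have $\Theta=\mathrm{id}$, and all coefficients are smooth in $\varepsilon$. Thus, up to negligible terms, $\langle\mathcal R(t,0),X\rangle$ equals
$$\int_Q\Bigl(\frac\mu{g^2}\partial_yv\cdot\partial_yX'-b\cdot X'\Bigr)+\sum_{i=0,1}\int_O\frac\beta g\,v\cdot X'\Big|_{y=i}+\int_\Sigma(p_+-p_-)\gamma X+\int_QR\cdot\varepsilon\nabla_x\hat X^y.$$
Here $X'=\nabla\Psi_{t,0}X^x$, and $R$ is piecewise smooth and independent of $\varepsilon$.

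The last term is also negligible. To see this, replace $R$ by $(1-\chi(r/\varepsilon))R$ and integrate by parts in $x$. In the first two terms we integrate by parts in $y$. By the definition of $v$, the boundary terms cancel and $-\int_Q\nabla p\cdot X'$ remains. This cancels the third term, by (3.5). ∎

We now take as unknown a path $W$ in $\mathbf V$ with $W(0)=0$, and set
$$U=U^{\rm a}+\dot W,\qquad\eta=\eta^{\rm in}+\gamma W,\qquad\eta^{\rm in}=f^{\rm in}-f^{\rm a}(0).$$
Then (3.4) holds automatically. In view of Lemma 3.1, it remains to solve
$$\mathcal A(t,\eta)\dot W+\mathcal R(t,\eta)+\bigl(P^{\rm a}+e'(J^{\rm a}+J\eta)-e'(J^{\rm a})\bigr)^\sharp=0\quad\text{on }\mathcal V.\tag{3.6}$$

### 3.4. The linearised problem

By Lemma 3.1(2), we can choose $K_0$ so that
$$\mathsf C=e''(J^{\rm a})+K_0\operatorname{diag}(1,0,0)$$
is uniformly positive definite. Put $B(t)\eta=\partial_\eta\mathcal R(t,0)\eta-K_0(\eta,0,0)^\sharp$. Since
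$$\int_\Sigma\eta\,\gamma X=\int_{\{r<0\}}X\cdot\nabla(\chi_0\eta),$$
Lemma 3.2 gives $\|B\eta\|_{\mathbf V'}+\|\dot B\eta\|_{\mathbf V'}\lesssim\|J\eta\|_{\mathbf Z}$. The linearisation of (3.6) is
$$A\dot W+(\mathsf CJ\gamma W)^\sharp+B\gamma W=F+P^\sharp,\qquad W(0)=0.\tag{3.7}$$

Lemma A.1 is used twice below, for forms whose bounds depend only on $A$ and $\mathsf C$. These two uses fix $\delta$, independently of $\varepsilon$.

**Lemma 3.3.** Let $P\in\mathbf Z$.

1. If $P_2=0$ at $y=0,1$, then $\|P^\sharp\|_{\mathbf V'}\lesssim\varepsilon^{-3/2}\|P\|_{\mathbf Z}$.
2. If $J\eta\in\mathbf H$, $F\in\mathbf V'$ and $(\mathsf CJ\eta-P)^\sharp=F$ on $\mathcal V$, then
$$\|J\eta\|_{\mathbf Z}\lesssim\|J\eta\|_{\mathbf H}+\|P\|_{\mathbf Z}+\varepsilon^{3/2}\|F\|_{\mathbf V'},$$
and $(\mathsf CJ\eta-P)_2=0$ at $y=0,1$.

*Proof.* (1) Expand $P_0,P_1$ in cosines and $P_2$ in sines. The boundary condition ensures that
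$$\sum(1+k^2)(1+n)^{2\delta}(1+\varepsilon m)|P_{kn}|^2\lesssim\|P\|^2_{\mathbf Z}.$$
The modes of $J\gamma X$ are bounded by $\varepsilon^{-1}(1+\varepsilon m)|(\gamma X)_{kn}|$. Now apply the Cauchy–Schwarz inequality and (3.2) with $\alpha=-\delta$.

(2) Call the mode $\xi=\mathrm e^{iks}\cos\pi ny$ *high* if $n\ge1$ or $\varepsilon|k|\ge1$. For a high mode, define $X_\xi$ by
$$X_\xi^r=\chi(mr)\,\xi,\qquad(X^s_\xi,X^y_\xi)=\frac{m\chi'(mr)}{k^2+\pi^2n^2/\varepsilon^2}\,(\partial_s\xi,\ \varepsilon^{-2}\partial_y\xi).$$
This field lies in $\mathcal V$ and has trace $\xi$, and $\|X_\xi\|_{V_0}^2\lesssim\varepsilon^2m$. Distinct modes are orthogonal in the collar coordinates. By duality,
$$\sum_{\rm high}(1+k^2)(1+n)^{2\delta}(\varepsilon^2m)^{-1}|\langle F,X_\xi\rangle|^2\lesssim\|F\|_{\mathbf V'}^2 .$$

Let $\eta'$ solve
$$\int_\Sigma J\eta'\cdot J\xi=\int_\Sigma(\mathsf CJ\eta-P)\cdot J\xi\qquad\text{for all }\xi\in H^1(\Sigma).$$
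Its high coefficients are $O(m^{-2}|\langle F,X_\xi\rangle|)$. On the other modes the norms of $\mathbf Z$ and $\mathbf H$ are equivalent. Hence
$$\|J\eta'\|_{\mathbf Z}\lesssim\varepsilon^{3/2}\|F\|_{\mathbf V'}+\|J\eta\|_{\mathbf H}+\|P\|_{\mathbf H}.$$
Being a sine series convergent in $\mathbf N$, the component $(J\eta')_2$ vanishes at $y=0,1$.

Put $\tilde P=P+J\eta'$ and $Y=\mathsf CJ\eta-\tilde P$. Then $\int_\Sigma Y\cdot J\xi=0$ for all $\xi\in H^1(\Sigma)$. By Lemma A.1, the solution map $\tilde P\mapsto J\eta$ of this coercive problem is bounded on $L^2(\Gamma_*;H^\delta)$. By difference quotients in $s$, it is bounded on $H^l(\Gamma_*;H^\delta)$ for $l=1,2$, and by interpolation for $l=\frac32$. Therefore
$$\sum_k(1+k^2)(1+\varepsilon|k|)\bigl(\|(J\eta)_k\|^2_{H^\delta}+\|Y_k\|^2_{H^\delta}\bigr)\lesssim\|\tilde P\|_{\mathbf Z}^2 .$$

The equation says that $\partial_yY_2=\varepsilon(Y_0-\partial_sY_1)$ and that $Y_2=0$ at $y=0,1$. We also have $\partial_y\eta=\varepsilon(J\eta)_2$ and $\partial_y\partial_s\eta=\varepsilon\partial_s(J\eta)_2$. The interpolation inequality
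$$\|\phi_k\|^2_{H^{1/2+\delta}}\lesssim(1+\varepsilon|k|)\|\phi_k\|^2_{H^\delta}+(1+\varepsilon|k|)^{-1}\|\partial_y\phi_k\|^2_{H^\delta}$$
thus bounds $Y_2$, $\eta$ and $\partial_s\eta$ in $\mathbf N$. Since $\mathsf C_{22}$ is smooth and positive, the definition of $Y_2$ then bounds $(J\eta)_2$ in $\mathbf N$. ∎

For $0<T'\le T$ we define
$$[\phi]_{T'}^2=\int_0^{T'}\!\!\int_0^{T'}\frac{\|\phi(t)-\phi(t')\|_{\mathbf H}^2}{|t-t'|^2}\,dt\,dt'+\int_0^{T'}\|\phi\|^2_{\mathbf H}\frac{dt}t,$$
$$\|(F,P)\|_{T'}=\|F\|_{L^2(0,T')}+[P]_{T'}+\|P\|_{L^2(0,T';\mathbf Z)}.$$
The first entry is measured in $\mathbf V'$ for data and in $\mathbf V$ for solutions.

**Proposition 3.4.** If $\|(F,P)\|_{T'}<\infty$, then (3.7) has exactly one solution on $(0,T')$ with $\|(\dot W,J\gamma W)\|_{T'}<\infty$. Uniformly in $\varepsilon$ and $T'$,
$$\|(\dot W,J\gamma W)\|_{T'}\lesssim\|(F,P)\|_{T'}.$$

*Proof. Step 1: coercivity.* We first work on the whole time axis, with $B=0$, and with $A$ and $\mathsf C$ extended by their values at $0$ and $T$. For $\lambda\ge1$ put
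$$\tilde W=\mathrm e^{-\lambda t}W,\qquad\tilde U=(\partial_t+\lambda)\tilde W,\qquad\phi=J\gamma\tilde W.$$
Consider the Hilbert space of those $\tilde W$ for which
$$\|\tilde W\|^2=\|\tilde U\|^2_{L^2V_0}+\|(\lambda+|\partial_t|)^{1/2}\phi\|^2_{L^2L^2}<\infty.$$
Testing the equation with $\tilde U'$ leads to the form
$$\mathfrak b(\tilde W,\tilde W')=\int\langle A\tilde U,\tilde U'\rangle\,dt+\langle\mathsf C\phi,(\partial_t+\lambda)\phi'\rangle .$$
It is bounded, because $\mathsf C$ is bounded and Lipschitz in time. Mollification in time shows that tests with $\tilde U'\in L^2(\mathbf R;\mathcal V)$ are dense. The variational problem is thus equivalent to the equation.

Let $\mathcal H$ be the Hilbert transform in time, normalised by $\mathcal H\partial_t=|\partial_t|$. By the symmetry of $\mathsf C$,
$$\langle\mathsf C\phi,\partial_t\phi\rangle=-\tfrac12\langle\dot{\mathsf C}\phi,\phi\rangle.$$
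The double integral formula for $|\partial_t|$, together with $\int|\mathsf C(t)-\mathsf C(t')|^2|t-t'|^{-2}dt'\lesssim1$, gives
$$\langle\mathsf C\phi,|\partial_t|\phi\rangle\ge c\,\||\partial_t|^{1/2}\phi\|^2-C\|\phi\|^2.$$
Hence, for $0<\vartheta\leq1$,
$$\mathfrak b(\tilde W,(1+\vartheta\mathcal H)\tilde W)\ge(c-C\vartheta)\bigl(\|\tilde U\|^2+\lambda\|\phi\|^2\bigr)+c\vartheta\,\||\partial_t|^{1/2}\phi\|^2-C\|\phi\|^2 .$$
For a small fixed $\vartheta$ and all $\lambda\ge\lambda_0$, the right side is at least $c'\|\tilde W\|^2$. As $1+\vartheta\mathcal H$ is invertible, the Lax–Milgram theorem gives a unique solution.

By Lemma 3.2(1) and the smoothness of $\mathsf C$, Lemma A.1 applies to this coercive form. It gives $\delta$ further derivatives in $y$. Conjugation by the flow of $\chi_0\partial_s$ for a time $\varsigma$ changes the form by $O(\varsigma)$, so difference quotients give one derivative $\mathcal L$. We conclude that
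$$\|\tilde U\|_{L^2\mathbf V}+\|(\lambda+|\partial_t|)^{1/2}\phi\|_{L^2\mathbf H}\lesssim\|\mathrm e^{-\lambda t}F\|_{L^2\mathbf V'}+\|(\lambda+|\partial_t|)^{1/2}\mathrm e^{-\lambda t}P\|_{L^2\mathbf H}.\tag{3.8}$$

*Step 2: causality.* Let $F$ and $P$ have compact support in $[t_0,\infty)$. The equation for $\tilde W$ depends holomorphically on $\lambda$ for $\operatorname{Re}\lambda>\lambda_0$, and a change of $\operatorname{Im}\lambda$ only modulates its solution. Thus $W$ is holomorphic in $\lambda$ and independent of $\operatorname{Im}\lambda$. It is therefore independent of $\lambda$.

The right side of (3.8) is $O(\lambda^{1/2}\mathrm e^{-\lambda t_0})$ as $\lambda\to\infty$. Hence $W=0$ for $t<t_0$.

*Step 3: the term $B$.* Suppose $\lambda\varepsilon^3\le1$. By Lemma 3.3(2), we may add $\lambda^{1/2}\|\phi\|_{L^2\mathbf Z}$ to the left of (3.8), provided we add $\lambda^{1/2}\|\mathrm e^{-\lambda t}P\|_{L^2\mathbf Z}$ to the right.

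Extend $B$ by zero outside $[0,T]$. The term $B\gamma W$ is then a perturbation of relative size $\lambda^{-1/2}$. We fix $\lambda$ large, and then take $\varepsilon$ small. A Neumann series gives existence, uniqueness and the estimate, and it preserves causality.

*Step 4: finite intervals.* Extend $F$ by zero. Reflect $P$ evenly about $T'$, and extend it by zero outside $(0,2T')$. The $H^{1/2}$ seminorm of this extension is $O([P]_{T'})$. Conversely, $[\,\cdot\,]_{T'}$ is bounded by the seminorm of any extension which vanishes for $t<0$. This gives existence and the estimate.

For uniqueness, let $W$ solve the homogeneous problem. Let $\psi(t)$ be a cut-off which equals $1$ for $t\le t_0<T'$ and vanishes near $T'$. Then $\psi W$ solves the problem on the whole axis with data $(\dot\psi AW,0)$. By causality it vanishes for $t<t_0$. ∎

We also need bounds which are uniform in time. The cross-section of the meniscus relaxes in a time of order $\varepsilon^3$, so we put
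$$\rho(t)=\min(t,\varepsilon^3),\qquad D=\rho\,\partial_t,\qquad\omega=(\varepsilon^3/\rho)^{1/2}.$$
For functions with values in a Banach space, let
$$|\psi|_\omega=\sup_{T'\le T}\omega(T')\|\psi\|_{L^2(0,T')},$$
$$\|\psi\|_{\mathcal T}=|\psi|_\omega+|D\psi|_\omega,\qquad\|\psi\|_{\mathcal M}=\|\psi\|_{L^\infty}+\varepsilon^{-3/2}|D\psi|_\omega .$$
For functions with values in $\mathbf Z$, let
$$[\phi]=\sup_{T'\le T}\omega(T')\bigl([\phi-\phi(0)]_{T'}+[D\phi]_{T'}\bigr),\qquad\|\phi\|_{\mathcal S}=\|\phi\|_{\mathcal M(\mathbf Z)}+[\phi].$$
Here $\phi(0)$ is the unique element for which $[\phi-\phi(0)]_{T'}$ is finite. The properties of these norms are proved in Lemma B.1.

**Proposition 3.5.** If $P(0)=0$, the solution of (3.7) on $(0,T)$ satisfies
$$\|W\|_{\mathcal X}:=\|\dot W\|_{\mathcal T(\mathbf V)}+\|J\gamma W\|_{\mathcal S}\lesssim L\bigl(\|F\|_{\mathcal T(\mathbf V')}+\|P\|_{\mathcal S}\bigr).$$

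*Proof.* Let the data have norm one, and write $\phi=J\gamma W$. By Lemma B.1(1), both $\omega(T')\|(F,P)\|_{T'}$ and $\omega(T')\|(DF,DP)\|_{T'}$ are bounded.

Since $\partial_tDW=D\dot W+\dot\rho\,\dot W$, the function $DW$ solves (3.7) with the data
$$F_1=DF-(DA)\dot W+\dot\rho A\dot W-(DB)\gamma W,\qquad P_1=DP-(D\mathsf C)\phi .$$
To justify this, let $t_\varsigma$ be the backward flow of $D$. It maps $(0,T')$ into itself and is $O(\varsigma)$-close to the identity in the Lipschitz norm. The quotient $(W-W\circ t_\varsigma)/\varsigma$ therefore solves (3.7) with data that stay bounded in $\|\cdot\|_{T'}$. Proposition 3.4 lets us pass to the weak limit.

Applying Proposition 3.4 to $W$ and $DW$ on each interval $(0,T')$, we obtain
$$\|\dot W\|_{\mathcal T}+[\phi]+|\phi|_{\omega,\mathbf Z}+|D\phi|_{\omega,\mathbf Z}\lesssim1 .$$
Lemma B.1(2) then gives $\varepsilon^{-3/2}|D\phi|_{\omega,\mathbf H}\lesssim1$ and $\|\phi\|_{L^\infty\mathbf H}\lesssim L$.

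It remains to replace $\mathbf H$ by $\mathbf Z$ in these two bounds. We apply Lemma 3.3(2) to the equations for $W$ and $DW$. The terms containing $B$ carry a factor $\varepsilon^{3/2}$ and are absorbed. For almost every $t$ we find
$$\|\phi\|_{\mathbf Z}\lesssim\|\phi\|_{\mathbf H}+\|P\|_{\mathbf Z}+\varepsilon^{3/2}\bigl(\|F\|_{\mathbf V'}+\|\dot W\|_{\mathbf V}\bigr),$$
$$\|D\phi\|_{\mathbf Z}\lesssim\|D\phi\|_{\mathbf H}+\|DP\|_{\mathbf Z}+\varepsilon^3\|\phi\|_{\mathbf Z}+\varepsilon^{3/2}\bigl(\|F_1\|_{\mathbf V'}+\|\partial_tDW\|_{\mathbf V}\bigr).$$
By Lemma B.1(1), the first line is $O(L)$ uniformly in time. The second gives $|D\phi|_{\omega,\mathbf Z}\lesssim\varepsilon^{3/2}$. ∎

### 3.5. Conclusion

*Proof of Theorem 2.3. Step 1: the fixed point.* With $\eta=\eta^{\rm in}+\gamma W$, put
$$\hat P(W)=P^{\rm a}+e'(J^{\rm a}+J\eta)-e'(J^{\rm a})-e''(J^{\rm a})J\gamma W .$$
Its initial value $P^{\rm in}$ does not depend on $W$, and $\|P^{\rm in}\|_{\mathbf Z}\lesssim\varepsilon+d$. By Lemma 3.1 and Young's law,
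$$P^{\rm in}_2=\partial_2e(Jf^{\rm in})=0\qquad\text{at }y=0,1.$$
Lemma 3.3(1) therefore gives $\|(P^{\rm in})^\sharp\|_{\mathbf V'}\lesssim\varepsilon^{-3/2}(\varepsilon+d)$.

Equation (3.6) is (3.7) with the data
$$\begin{aligned}F(W)&=-\bigl(\mathcal A(t,\eta)-A\bigr)\dot W-\bigl(\mathcal R(t,\eta)-\partial_\eta\mathcal R(t,0)\gamma W\bigr)-\mathrm e^{-t/\varepsilon^3}(P^{\rm in})^\sharp,\\P(W)&=-\hat P(W)+\mathrm e^{-t/\varepsilon^3}P^{\rm in},\end{aligned}$$
and $P(W)$ vanishes at $t=0$. Rescaling time shows that $\|\mathrm e^{-t/\varepsilon^3}\|_{\mathcal T}\lesssim\varepsilon^{3/2}$ and $\|\mathrm e^{-t/\varepsilon^3}\|_{\mathcal S}\lesssim L$. By Lemmas 3.2 and B.1,
$$\|F(0)\|_{\mathcal T}+\|P(0)\|_{\mathcal S}\lesssim L(\varepsilon^{1/2}+d),$$
where the argument $0$ means $W=0$.

Apart from terms independent of $W$, the data consist of $(\mathcal A(t,\eta)-A)\dot W$ and of the second-order Taylor remainders of $\mathcal R$ and $e'$ at $\eta=0$. We write their differences by Taylor's formula with integral remainder. For $F$ we use Lemmas 3.2(2) and B.1(1), and for $P$ we use Lemma B.1(3). On any small ball $\|W\|_{\mathcal X}\le R$ this gives
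$$\|F(W)-F(W')\|_{\mathcal T}+\|P(W)-P(W')\|_{\mathcal S}\lesssim(R+d)\|W-W'\|_{\mathcal X}.$$

By Proposition 3.5, the associated solution map sends $0$ to a point of norm $O(R_\varepsilon)$, and has Lipschitz constant $CL(R+d)$ on this ball. Since $d\le L^{-4}$, we have $LR_\varepsilon\to0$. The map is thus a contraction of the ball of radius $c/L$, for a small $c>0$. Its unique fixed point there satisfies $\|W\|_{\mathcal X}\lesssim R_\varepsilon$.

*Step 2: the estimates.* The bound on $J\eta$ follows from $\mathbf Z\subset C(\overline\Sigma)$, which also shows that the menisci are $C^1$. By Lemma B.1(1), $\dot W$ is bounded in $\mathbf V$ for each $\varepsilon$, so $u$ is bounded in $H^1$.

By construction,
$$|u-(v,0)|\circ\Xi\lesssim R_\varepsilon+\mathbf 1_{|r|\le K\varepsilon}+|\partial_t\hat W| .$$
This proves the estimate for the velocity. It also gives the corresponding $L^2$ estimate for its traces on the plates.

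*Step 3: return to the physical problem.* At $y=0,1$ we have $(\mathsf CJ\gamma W-P(W))_2=\partial_2e(Jf)$. This vanishes for almost every $t$ by Lemma 3.3(2), and for all $t>0$ by continuity. Thus Young's law holds.

Let $\mathbf X$ be a test field as in Definition 2.1, and set $X=\mathcal P^{-1}\mathbf X$. Then $\hat X$ is a smooth function of $G$, so $X\in V_0$. Its trace $\xi=\gamma X$ is a smooth function of $Jf$, so $\xi\in\mathbf N$.

The pairing $\int_\Sigma P\cdot J\xi$ is continuous on $\mathbf N\times\mathbf N$, if its last term is read in the duality between $H^{1/2-\delta}(I)$ and $H^{\delta-1/2}(I)$. The partial Fourier sums of $X$ in $y$ lie in $\mathcal V$ and converge in $V_0$, and their traces converge in $\mathbf N$. Hence (3.6) may be tested with $X$.

For smooth $f$, differentiating (3.1) along the flow of $\mathbf X$ gives
$$\varepsilon^{-1}\delta F_\varepsilon[\mathbf X]=\varepsilon^{-2}\lambda^*\int_{E_\varepsilon}\operatorname{div}\mathbf X+\int_\Sigma e'(Jf)\cdot J\xi .$$
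Both sides are continuous in $Jf\in\mathbf N$, so the formula holds for our $f$ by approximation. The divergence term vanishes, and by Lemma 3.1(3), equation (3.6) becomes (2.2). The transport equation is (3.4). ∎

*Proof of Corollary 2.6.* Choose a smooth field $Y(t,x)$ with $\operatorname{div}Y=-1$ near $\overline{E(t)}$. It is obtained by solving a Poisson equation with a compensating source in the vapour.

Fix $t$. Replace $z$ by $z+\varsigma$, and compose $\Psi$ with the flow of $Y/(g+\varsigma)$. This preserves the Jacobian condition of Lemma 2.2 near the liquid. The velocity of $\Phi$ at $\varsigma=0$ is
$$\mathbf X=\bigl(Y/g,\ \varepsilon y+\varepsilon g^{-1}Y\cdot\nabla(h_0+yg)\bigr),$$
which is admissible in the definition of $\mathfrak f_\varepsilon$.

Differentiate (3.1) in $\varsigma$ at fixed $f$. On the right we may then replace $Jf$ by $J^{\rm a}$ and $\varepsilon$ by $0$, with an error $O(R_\varepsilon)$. By the envelope theorem, what remains is the derivative of the reduced energy $\kappa z|\Gamma|-\overline\sigma z^{-1}\int_E\zeta$. Using (2.3), we obtain
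$$\varepsilon^{-1}\delta F_\varepsilon[\mathbf X]=-\frac{\overline\sigma a}{\varepsilon z^2}+\kappa|\Gamma|+\frac{\overline\sigma}{z^2}\int_E\zeta+\int_\Gamma p\,Y\cdot\nu+O(R_\varepsilon).$$

The bulk viscous term is $O(\varepsilon)$ in $L^2(0,T)$, since $\nabla\mathbf X$ is bounded. By the trace estimate of Step 2, the friction and body force terms sum to
$$-\int_E\nabla p\cdot Y=-\int_\Gamma p\,Y\cdot\nu-\int_Ep,$$
up to $O(R_\varepsilon)$ in $L^2(0,T)$. Adding these contributions proves the claim. ∎

## Appendix A. Fractional derivatives across the gap

We use the following standard facts about Sobolev spaces on $I$; see [LM, RS].

- The cosine coefficients with weight $(1+n)^\alpha$ give an equivalent norm on $H^\alpha(I)$ for $-\frac12<\alpha\le1$.
- The sine coefficients do so for $|\alpha|<\frac12$. For $\frac12<\alpha\le1$ they do so on the functions vanishing at both endpoints.
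- Multiplication by a $C^1$ function is bounded on $H^\alpha(I)$ for $|\alpha|<\frac12$.
- For $0<\delta\leq\frac14$, the space $H^{1/2+\delta}(I)$ is an algebra of multipliers of $H^\delta(I)$. Composition with a smooth function is a smooth map on it, with derivatives bounded on bounded sets.

The chain and product rules in $s$ transfer the last statement to $\mathbf N$ and $\mathbf H$.

The next lemma is an elementary form of Šneĭberg's stability principle [Sn].

**Lemma A.1.** Let a Hilbert space be the orthogonal sum of the eigenspaces of $\Lambda$. Suppose that a bilinear form satisfies
$$\mathfrak b(U,U)\ge c\|U\|^2,\qquad|\mathfrak b(\Lambda^{-\alpha}U,\Lambda^\alpha X)|\le M\|U\|\|X\|\quad(|\alpha|\le\tfrac14)$$
on finite sums of eigenvectors. Then $\mathfrak b(\Lambda^{-\delta}\cdot,\Lambda^\delta\cdot)$ is coercive with constant $c/2$ for all $0<\delta\le\delta_0(c/M)$. Consequently, the solution of $\mathfrak b(U,\cdot)=F$ satisfies
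$$\|\Lambda^\delta U\|\le\frac2c\sup_{\|X\|\le1}|F(\Lambda^\delta X)|.$$

*Proof.* After complexification, imaginary powers of $\Lambda$ are unitary. The entire function $\alpha\mapsto\mathfrak b(\Lambda^{-\alpha}U,\Lambda^\alpha U)$ is therefore $O(M\|U\|^2)$ on the disc $|\alpha|\le\frac14$. By the Schwarz lemma, its values at $\delta$ and $0$ differ by $O(M\delta\|U\|^2)$. This proves coercivity. The last claim is the Lax–Milgram theorem for the conjugated form. ∎

## Appendix B. The norms in time

**Lemma B.1.** The following hold uniformly in $\varepsilon$.

1. We have $|\psi|_\omega\lesssim\|\psi\|_{L^\infty}\lesssim\varepsilon^{-3/2}\|\psi\|_{\mathcal T}$ and $\|\psi\|_{\mathcal T}\lesssim\|\psi\|_{\mathcal M}$. Bounded bilinear products map $\mathcal M\times\mathcal M$ to $\mathcal M$, and $\mathcal M\times\mathcal T$ to $\mathcal T$. A bounded map of $(t,\psi)$ with bounded derivative sends bounded sets of $\mathcal M$ to bounded sets of $\mathcal M$.
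2. We have $\varepsilon^{-3/2}|D\phi|_{\omega,\mathbf H}\lesssim[\phi]$ and $\|\phi-\phi(0)\|_{L^\infty\mathbf H}\lesssim L[\phi]$.
3. Composition with a smooth function of $(t,s,y,\varepsilon,\phi)$ sends bounded sets of $\mathcal S$ to bounded sets of $\mathcal S$. In particular, $\mathcal S$ is an algebra.

*Proof.* Let $I_t=(t-\rho(t)/2,\,t)$. On this interval, $\rho$ is comparable to $|I_t|$.

(1) The first inequality holds because $\omega(T')^2T'=\max(\varepsilon^3,T')$. The second follows from
$$\|\psi(t)\|^2\lesssim\rho(t)^{-1}\int_{I_t}\|\psi\|^2+\|D\psi\|^2.$$
The other claims follow from these two inequalities, by the product and chain rules.

(2) Let $t_1$ and $t_2$ lie in the first and last thirds of $I_t$. Then $\phi(t_2)-\phi(t_1)=\int_{t_1}^{t_2}D\phi/\rho$, and $\int_{t_1}^{t_2}1/\rho$ is comparable to $1$. For $t_3\in I_t$ it follows that
$$\|D\phi(t_3)\|_{\mathbf H}\lesssim\|\phi(t_2)-\phi(t_1)\|_{\mathbf H}+\frac1{|I_t|}\int_{I_t}\|D\phi(t_3)-D\phi(t')\|_{\mathbf H}\,dt'.$$
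Square this, average over $t_1,t_2,t_3$, and sum over a tiling of $(0,T')$ by such intervals. The result is
$$\int_0^{T'}\|D\phi\|_{\mathbf H}^2\frac{dt}\rho\lesssim[\phi-\phi(0)]_{T'}^2+[D\phi]^2_{T'}.\tag{B.1}$$
Since $\rho\le\varepsilon^3$, this gives the first claim.

It also shows that $\phi(t)$ differs by $O([\phi])$ from its mean over $I_t$. Doubling an interval changes the mean by $O([\phi])$, and $O(L)$ doublings lead from $I_t$ to $(0,t)$. The mean of $\phi-\phi(0)$ over $(0,t)$ is again $O([\phi])$. This gives the second claim.

(3) The function $t$ is bounded in $\mathcal S$, so we may regard it as a component of $\phi$. For a smooth function $c$, and for $\phi,\phi'$ bounded in $\mathbf N$, the inclusion $\mathbf N\cdot\mathbf H\subset\mathbf H$ gives
$$\|c(\phi)-c(\phi')\|_{\mathbf H}\lesssim\|\phi-\phi'\|_{\mathbf H}.$$
The second term of $\|\phi\|_{\mathbf Z}^2$ is comparable to
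$$\varepsilon\int_0^1\|\phi(\cdot+\varsigma)-\phi\|_{\mathbf H}^2\,\varsigma^{-2}d\varsigma,$$
where the translation is in $s$. Hence composition is bounded on $\mathbf Z$, and in particular $\mathbf Z$ is an algebra. This bounds $c(\phi)$ in $\mathcal M(\mathbf Z)$. The same Lipschitz estimate gives $[c(\phi)-c(\phi(0))]_{T'}\lesssim[\phi-\phi(0)]_{T'}$.

Finally, $Dc(\phi)=\psi D\phi$, where $\psi=c'(\phi)$ is bounded in $\mathcal M(\mathbf N)$. Therefore
$$[\psi D\phi]^2_{T'}\lesssim[D\phi]_{T'}^2+\int_0^{T'}\|D\phi(t)\|_{\mathbf H}^2\int_0^{T'}\frac{\|\psi(t)-\psi(t')\|^2_{\mathbf N}}{|t-t'|^2}\,dt'\,dt .$$
The part of the inner integral with $|t-t'|\ge\rho(t)/2$ is $O(1/\rho(t))$, because $\psi$ is bounded. By Hardy's inequality, the remaining part is at most
$$C\rho(t)^{-2}\int_0^{\min(2t,T)}\|D\psi\|^2_{\mathbf N}\lesssim\rho(t)^{-1}.$$
Now (B.1) completes the proof. ∎

## References

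[ABC] N. D. Alikakos, P. W. Bates and X. Chen, *Convergence of the Cahn–Hilliard equation to the Hele-Shaw model*, Arch. Rational Mech. Anal. 128 (1994).

[BC] G. Bayada and M. Chambat, *The transition between the Stokes equations and the Reynolds equation: a mathematical proof*, Appl. Math. Optim. 14 (1986).

[CJW] G. Cardone, W. Jäger and J. L. Woukeng, *Derivation and analysis of a nonlocal Hele-Shaw–Cahn–Hilliard system for flow in thin heterogeneous layers*, arXiv:2404.02306.

[DGL] L. Dedè, H. Garcke and K. F. Lam, *A Hele-Shaw–Cahn–Hilliard model for incompressible two-phase flows with different densities*, arXiv:1701.05070.

[DPSW] P. Dondl, L. Pastewka, L. Sciaraffia and Y. Wang, *A capillary problem, its dimension reduction, and its phase-field approximation*, arXiv:2609.14109.

[ES] J. Escher and G. Simonett, *Classical solutions for Hele-Shaw models with surface tension*, Adv. Differential Equations 2 (1997).

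[GKLMS] M. V. Gnann, H. Knüpfer, K. M. Lam, N. Masmoudi and J. Sauer, *Stokes flow in a wedge with a moving contact point: well-posedness with a fixed contact angle and Navier slip*, arXiv:2611.22008.

[GP] M. Günther and G. Prokert, *A justification for the thin film approximation of Stokes flow with surface tension*, J. Differential Equations 245 (2008).

[GT] Y. Guo and I. Tice, *Stability of contact lines in fluids: 2D Stokes flow*, Arch. Ration. Mech. Anal. 227 (2018).

[GTY] Y. Guo, I. Tice and X. Yang, *Asymptotic stability of capillary surfaces in three dimensions*, arXiv:2611.40143.

[HS] H. S. Hele-Shaw, *The flow of water*, Nature 58 (1898).

[HuS] C. Huh and L. E. Scriven, *Hydrodynamic model of steady movement of a solid/liquid/fluid contact line*, J. Colloid Interface Sci. 35 (1971).

[Ka] S. Kaplan, *Abstract boundary value problems for linear parabolic equations*, Ann. Scuola Norm. Sup. Pisa 20 (1966).

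[KM] H. Knüpfer and N. Masmoudi, *Darcy's flow with prescribed contact angle: well-posedness and lubrication approximation*, Arch. Ration. Mech. Anal. 218 (2015).

[LBP] S. B. Lunowa, C. Bringedal and I. S. Pop, *On an averaged model for immiscible two-phase flow with surface tension and dynamic contact angle in a thin strip*, Stud. Appl. Math. 147 (2021).

[LM] J.-L. Lions and E. Magenes, *Non-homogeneous boundary value problems and applications I*, Springer, 1972.

[Mo] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).

[PH] C.-W. Park and G. M. Homsy, *Two-phase displacement in Hele Shaw cells: theory*, J. Fluid Mech. 139 (1984).

[RS] T. Runst and W. Sickel, *Sobolev spaces of fractional order, Nemytskij operators, and nonlinear partial differential equations*, de Gruyter, 1996.

[Sch] B. Schweizer, *A well-posed model for dynamic contact angles*, Nonlinear Anal. 43 (2001).

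[Sn] I. Ja. Šneĭberg, *Spectral properties of linear operators in interpolation families of Banach spaces*, Mat. Issled. 9 (1974).

[ST] P. G. Saffman and G. I. Taylor, *The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid*, Proc. Roy. Soc. London A 245 (1958).

[STW] M. J. Shelley, F.-R. Tian and K. Wlodarski, *Hele-Shaw flow and pattern formation in a time-dependent gap*, Nonlinearity 10 (1997).
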